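\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Is}{\mathrm{Is}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\R}{\mathbb{R}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{Quasiconformal conjugacy of conservative groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension $d\ge 3$ we construct a discrete uniformly quasiconformal group which acts conservatively on the $d$-sphere and is not quasiconformally conjugate to a M\"obius group. Thus Tukia's conjugacy theorem fails under the hypothesis with which Sullivan proved Mostow rigidity. We also show that Sullivan's theorem does hold in complex hyperbolic space. In particular, complex hyperbolic manifolds of bounded injectivity radius are Mostow rigid.
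\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a rank one symmetric space of non-compact type other than the real hyperbolic plane, with isometry group $\Is(X)$. Its boundary $\partial X$ is a sphere on which $\Is(X)$ acts conformally. For real hyperbolic space this is the action of the M\"obius group on the round sphere $S^d$.

A countable group of quasiconformal maps of $\partial X$ is called \emph{conservative} if it has no \emph{wandering set}, namely no Borel set of positive Lebesgue measure whose translates are pairwise disjoint. For a discrete group of isometries this is a much weaker demand than that almost every point be a conical limit point.

There are two classical questions about quasiconformal conjugacy. The \emph{uniqueness} question asks whether a quasiconformal conjugacy between two groups of isometries must be conformal. The \emph{existence} question, raised by Gehring and Palka \cite{GP}, asks whether a uniformly quasiconformal group must be quasiconformally conjugate to a group of isometries.

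Consider the round sphere $S^d$. Uniqueness was proved by Mostow for uniform lattices \cite{Mo} and by Sullivan for all conservative discrete groups \cite{Su}. Existence always holds if $d=2$ \cite{Su,Tu80}. If $d\ge3$ it holds provided that the conical limit set has positive measure, by a theorem of Tukia \cite[Theorem G]{Tu86}; see also the survey \cite[\S12]{Ma13}. Our first result says that Sullivan's hypothesis cannot take the place of Tukia's.

\begin{theorem}\label{thm:example}
Let $d\ge3$ and $\varepsilon>0$. There is a discrete free group of $(1+\varepsilon)$-quasiconformal homeomorphisms of $S^d$ which is conservative and is not quasiconformally conjugate to a group of M\"obius transformations.
\end{theorem}

Groups that are not conjugate to M\"obius groups were found by Tukia \cite{Tu81}, Martin \cite{Ma86}, Freedman and Skora \cite{FS} and McKemie \cite{McK}. The discrete examples known to us have a non-empty domain of discontinuity, so none of them is conservative. The group in Theorem \ref{thm:example} has infinite rank. We do not know whether a finitely generated example exists.

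\subsection*{Complex hyperbolic space}
We turn to uniqueness in the other rank one geometries. In the quaternionic and octonionic cases every quasiconformal map is conformal by the work of Pansu \cite{Pa}. Our second result deals with the remaining case.

\begin{theorem}\label{thm:rigidity}
Let $X$ be the complex hyperbolic space of complex dimension at least two and $\Gamma\le\Is(X)$ be a conservative discrete subgroup. If $f$ is a quasiconformal homeomorphism of $\partial X$ with $f\Gamma f^{-1}\le\Is(X)$ then $f\in\Is(X)$.
\end{theorem}

The closest earlier theorems are those of Yue \cite{Yu} and of Hersonsky and Paulin \cite{HP} for groups of divergence type. Apanasov \cite{Ap} has announced non-rigid complex hyperbolic groups with full limit set, and refers there to generalizations of Sullivan's theorem. All the proofs we know of in the complex case require divergence type or conical limit points.

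Conservativity can be read off from the geometry of the quotient. This gives the following, whose real hyperbolic counterpart is found in \cite{Su} and \cite[Chapter 2]{McM}.

\begin{cor}\label{cor:manifolds}
Let $X$ be as in Theorem \ref{thm:rigidity} and $\Gamma\backslash X$ be a complex hyperbolic manifold. Assume either that its injectivity radius is bounded from above, or that for some point $o \in X$
\[
\liminf_{R\to\infty}\frac{\vol\, B_{\Gamma\backslash X}(\Gamma o,R)}{\vol\, B_X(o,R)}=0.
\]
Then every bi-Lipschitz homeomorphism from $\Gamma\backslash X$ onto a complex hyperbolic manifold is homotopic to an isometry.
\end{cor}

For instance, this applies to every regular cover of a closed complex hyperbolic manifold apart from $X$ itself. If the deck group is non-amenable then the conical limit set has measure zero. Theorem \ref{thm:rigidity} also applies to non-trivial discrete invariant random subgroups, and more generally to stationary ones, see Proposition \ref{prop:stationary}.

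\subsection*{On our methods}
Both theorems rely on the fact that an invariant measurable conformal structure is standard at almost every horospherical limit point (Corollary \ref{cor:structure}). As in \cite{Su}, we use elements that bring a point back to a Lusin set with bounded Jacobian. We then zoom in, in the manner of \cite{Tu86,McM}, at the point and at its image simultaneously. The limit is a constant structure preserved by two distinct horospherical subgroups. This step is purely group theoretic, and so it applies to the Heisenberg group as well as to Euclidean space.

For Theorem \ref{thm:example} we fill almost all of the complement of a wedge by round balls, and reflect repeatedly in the balls and in the wedge. The connection between such reflections and the rigidity of packings is familiar from the work of Bonk, Kleiner and Merenkov \cite{BKM}. The difficulty is that each reflection in the wedge adds to the dilatation. We remove the accumulated dilatation by a slow radial interpolation near the center of each ball. The interpolation itself increases the dilatation slightly, but only in a shell of fixed modulus. The balls are chosen in stages with summable errors, in the spirit of Anosov and Katok \cite{AK}, and each stage is arranged in clusters that avoid these shells.

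\subsection*{Organization of the paper}
In \S\ref{sec:conservative} we discuss conservative groups of isometries. Invariant structures are studied in \S\ref{sec:fields}, and Theorem \ref{thm:rigidity} is deduced in \S\ref{sec:mostow}. The group of Theorem \ref{thm:example} is constructed in \S\ref{sec:construction} and its properties are established in \S\ref{sec:properties}.

\subsection*{Notations}
\begin{itemize}
\item If $E$ is a Euclidean ball then $tE$ is the concentric ball with $t$ times the radius.
\item $|\cdot|$ stands for the Euclidean norm of a vector and for the operator norm of a linear or bilinear map.
\end{itemize}

\section{Conservative groups of isometries}\label{sec:conservative}

Let $X$ be as in the introduction, with a base point $o$, and let $\Gamma\le \Is(X)$ be a discrete subgroup. Most of this section is standard, see \cite{Su,Ka}. The proofs are short and we include them.

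\subsection*{Visual measures}
For $\xi\in\partial X$ let $t\mapsto\xi(t)$ be the unit speed ray from $o$ to $\xi$ and let $\beta_\xi(x)=\lim_{t \to \infty} (d(x,\xi(t))-t)$ be its Busemann function. Let $\sigma_x$ be the visual probability measure on $\partial X$ seen from $x\in X$, and write $\sigma=\sigma_o$. Then $g_*\sigma_x=\sigma_{gx}$ and $\frac{d\sigma_x}{d\sigma}(\xi)=e^{-Q\beta_\xi(x)}$, where $Q$ is the volume entropy of $X$. In particular
\begin{equation}\label{eq:harnack}
\sigma_y\le e^{Qd(x,y)}\sigma_x\qquad\forall x,y\in X.
\end{equation}
The Jacobian of an isometry $g$ with respect to $\sigma$ is $J_g(\xi)=e^{-Q\beta_\xi(g^{-1}o)}$.

\begin{theorem}[Fatou's theorem \cite{HK}]\label{thm:fatou}
Let $E\subset\partial X$ be a Borel set. Then $\lim_{t\to\infty}\sigma_{\xi(t)}(E)=1$ for almost every $\xi\in E$.
\end{theorem}

\subsection*{Horospherical limit points}
Let $\Lambda_h(\Gamma)$ be the set of points $\xi$ for which there is some $c>0$ such that $J_\gamma(\xi)\ge c$ for infinitely many $\gamma\in\Gamma$. Equivalently, some horoball based at $\xi$ contains infinitely many points of the orbit $\Gamma o$. This set is unchanged upon moving the base point or passing to a subgroup of finite index.

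\begin{lemma}\label{lem:equivalent}
Assume that the stabilizer of $o$ in $\Gamma$ is trivial and denote
\[
V_o=\{\xi\in\partial X: J_\gamma(\xi)<1\quad\forall\gamma\in\Gamma\setminus\{e\}\}.
\]
The following are equivalent: (1) $\Gamma$ is conservative, (2) $\sigma(V_o)=0$, (3) $\sigma(\Lambda_h(\Gamma))=1$.
\end{lemma}

\begin{proof}
The translates of $V_o$ are pairwise disjoint since $J_{\gamma^{-1}}(\gamma\xi)J_\gamma(\xi)=1$. So (1) implies (2).

The functions $J_\gamma$ are real analytic and pairwise distinct, so they take pairwise distinct values at almost every point. Hence for almost every $\xi\notin\Lambda_h(\Gamma)$ there is a unique $\gamma$ maximizing $J_\gamma(\xi)$, and then $\gamma\xi\in V_o$. So (2) implies (3).

A wandering set $V$ satisfies $\int_V\sum_\gamma J_\gamma\,d\sigma\le1$, while the sum diverges on $\Lambda_h(\Gamma)$. So (3) implies (1).
\end{proof}

The next lemma is a form of Maharam's recurrence theorem \cite{Mah}.

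\begin{lemma}\label{lem:returns}
Let $E\subset\Lambda_h(\Gamma)$ be a Borel set. For almost every $\xi\in E$ there are infinitely many $\gamma\in\Gamma$ with $\gamma\xi\in E$ and $\frac12\le J_\gamma(\xi)\le2$.
\end{lemma}

\begin{proof}
The action $\gamma(\xi,t)=(\gamma\xi,t/J_\gamma(\xi))$ on $\partial X\times(0,\infty)$ preserves the measure $d\sigma\,dt$. Let $E_m$ be the set of points of $E$ admitting at most $m$ elements $\gamma$ as in the statement. Put $Z=E_m\times[1,2]$. Then $\sum_\gamma 1_{\gamma Z}\le m$ everywhere. The function $\psi(\xi,t)=e^{-t}$ has integral one, and therefore
\[
\int_Z\sum_{\gamma\in\Gamma}\psi(\gamma z)\,dz=\int\psi\sum_{\gamma\in\Gamma}1_{\gamma Z}\le m .
\]
The sum on the left is infinite at every point of $Z$ because $E\subset\Lambda_h(\Gamma)$. We conclude that $\sigma(E_m)=0$ for all $m$.
\end{proof}

\subsection*{Criteria for conservativity}
Let $V$ be a wandering set and $\gamma\in\Gamma\setminus\{e\}$. We have $\sigma_x(V)+\sigma_x(\gamma V)\le1$ and $\sigma_x(\gamma V)=\sigma_{\gamma^{-1}x}(V)$. By Equation (\ref{eq:harnack}) we get
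\begin{equation}\label{eq:wandering}
\sigma_x(V)\left(1+e^{-Qd(x,\gamma x)}\right)\le1\qquad\forall x\in X.
\end{equation}
Write $\ell_\Gamma(x)=\inf_{\gamma\ne e}d(x,\gamma x)$. It follows that $\ell_\Gamma(x_i)\to\infty$ whenever $\sigma_{x_i}(V)\to1$.

\begin{prop}\label{prop:criteria}
If $\Gamma$ is torsion-free and satisfies either hypothesis of Corollary \ref{cor:manifolds} then $\Gamma$ is conservative.
\end{prop}

\begin{proof}
Assume that $\Gamma$ is not conservative. The function $\ell_\Gamma$, which is twice the injectivity radius, is unbounded by Theorem \ref{thm:fatou} and Equation (\ref{eq:wandering}).

Moreover $\sigma(V_o)>0$ by Lemma \ref{lem:equivalent}. For $\xi\in V_o$ and $\gamma\ne e$ we have $d(\xi(t),\gamma o)-t\ge\beta_\xi(\gamma o)>0$. So the cone over $V_o$ lies in the open Dirichlet domain at $o$ and embeds in $\Gamma\backslash X$. The ratio of volumes is therefore at least $\sigma(V_o)$ for every $R$.
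\end{proof}

Let $G$ be the identity component of $\Is(X)$ and $K$ be the stabilizer of $o$ in $G$.

\begin{prop}\label{prop:stationary}
Let $\mu$ be an absolutely continuous bi-$K$-invariant probability measure on $G$. Let $\nu$ be a Borel probability measure on the space of non-trivial discrete subgroups of $G$ which is $\mu$-stationary under conjugation. Then $\nu$-almost every subgroup is conservative.
\end{prop}

\begin{proof}
Let $g_1,g_2,\ldots$ be independent with law $\mu$ and put $x_i=g_1^{-1}\cdots g_i^{-1}o$. A finite Borel function on a stationary space almost surely does not tend to infinity along the random walk; see \cite[Corollary 2.3]{GL}, which we apply to each ergodic component. For the function $\Gamma\mapsto\ell_\Gamma(o)$ this says that $\liminf_i\ell_\Gamma(x_i)<\infty$ almost surely, for $\nu$-almost every $\Gamma$.

The sequence $x_i$ converges almost surely to a boundary point $\zeta$ with law $\sigma$ \cite{Fu}. The conditional law of $\zeta$ given the first $i$ steps is $\sigma_{x_i}$. If $\Gamma$ had a wandering set $V$ then $\sigma_{x_i}(V)\to1$ with probability $\sigma(V)>0$ by martingale convergence. This would force $\ell_\Gamma(x_i)\to\infty$ by Equation (\ref{eq:wandering}).
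\end{proof}

\section{Invariant structures on the horospherical limit set}\label{sec:fields}

Let $A=\{a_t\}\le G$ be the group of transvections along a unit speed geodesic $t\mapsto a_to$ with endpoints $\xi_\pm$. The stabilizers of $\xi_+$ and $\xi_-$ are $P=LN$ and $L\overline N$ respectively. Here $N$ and $\overline N$ are the unipotent radicals, $L=MA$, and $M$ is the centralizer of $A$ in $K$. We have
\[
a_{-t}\,n\,a_t\to e\quad\text{and}\quad a_t\,\bar n\,a_{-t}\to e\qquad\text{as } t\to+\infty
\]
locally uniformly in $n\in N$ and $\bar n\in\overline N$. The set $\Omega=\overline NLN$ is open and conull in $G$. Each $h\in\Omega$ is uniquely and continuously written as $h=\bar n(h)\,l(h)\,n(h)$. For $E\subset\partial X$ denote $\widetilde E=\{g\in G:g\xi_+\in E\}$.

\begin{theorem}\label{thm:fields}
Let $\Gamma\le G$ be a discrete subgroup and $Y$ be a separable metric space with a continuous action of $L$. Let $Z\subset\partial X$ be a $\Gamma$-invariant conull Borel set and $F:\widetilde Z\to Y$ be a Borel map satisfying
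\begin{equation}\label{eq:field}
F(\gamma gln)=l^{-1}F(g)\qquad\forall\gamma\in\Gamma,\ g\in\widetilde Z,\ l\in L,\ n\in N.
\end{equation}
Then for almost every $\xi\in\Lambda_h(\Gamma)$ and every $g$ with $g\xi_+=\xi$ the point $F(g)$ is fixed by $L$.
\end{theorem}

We first examine the maps that will arise from $F$ in the limit.

\begin{lemma}\label{lem:constant}
Let $y\in Y$ and define $\Phi:\Omega\to Y$ by $\Phi(h)=l(h)^{-1}y$. Assume that some $u\in N\setminus\{e\}$ satisfies $\Phi(uh)=\Phi(h)$ for almost every $h$. Then $y$ is fixed by $L$.
\end{lemma}

\begin{proof}
The elements of $G$ whose left translation preserves $\Phi$ almost everywhere form a subgroup $H$. It contains $\overline N$ and $u$. As $u\xi_-\ne\xi_-$ there is some $\bar n\in\overline N$ with $\bar nu\xi_-=\xi_+$. The element $\bar nu$ conjugates $\overline N$ to $N$. Since $N$ and $\overline N$ generate $G$ we get $H=G$. In particular $\Phi(lh)=\Phi(h)$ almost everywhere for each $l\in L$. Both sides are continuous on $\Omega$, and evaluating at $h=e$ gives $l^{-1}y=y$.
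\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fields}]
Fix $\varepsilon>0$. By Lusin's theorem $F$ is continuous on some compact set $K_0\subset K\cap\widetilde Z$ of Haar measure greater than $1-\varepsilon$. The set $E=K_0\xi_+$ is compact and $\sigma(E)>1-\varepsilon$. It follows from Equation (\ref{eq:field}) and the compactness of $K_0$ that $F$ is continuous on the closed set $\widetilde E=K_0P$. By Theorem \ref{thm:fatou} and Egorov's theorem there is a Borel set $E'\subset E$ with $\sigma(E')>1-\varepsilon$ such that
\begin{equation}\label{eq:uniform}
\lim_{t\to\infty}\ \inf_{\xi\in E'}\sigma_{\xi(t)}(E)=1.
\end{equation}

By Lemma \ref{lem:returns}, almost every $\xi\in E'\cap\Lambda_h(\Gamma)$ admits distinct elements $\gamma_i\in\Gamma$ with $\gamma_i\xi\in E'$ and $\frac12\le J_{\gamma_i}(\xi)\le2$. Fix such a point $\xi=k\xi_+$, where $k\in K$, and put $y=F(k)$. As $\varepsilon$ is arbitrary it is enough to show that $y$ is fixed by $L$. We will pass to subsequences freely.

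Write $\gamma_ik=g_in_i$ with $g_i=k_ia_{s_i}\in KA$ and $n_i\in N$. The numbers $s_i$ are bounded since $J_{\gamma_i}(\xi)=e^{-Qs_i}$. So $g_i\to g\in\widetilde E$. We have $F(g_i)=y$ for all $i$, and hence $F(g)=y$. The discreteness of $\Gamma$ implies that $n_i\to\infty$. We may therefore choose $t_i\to+\infty$ so that the elements $u_i=a_{-t_i}n_ia_{t_i}$ converge to some $u\in N\setminus\{e\}$. Note that
\begin{equation}\label{eq:zoom}
\gamma_i\,k\,a_{t_i}=g_i\,a_{t_i}\,u_i.
\end{equation}

Let $B_i$ be the set of $\eta\in\partial X$ such that $ka_{t_i}\eta\notin E$ or $g_ia_{t_i}u_i\eta\notin E$. Then
\[
\sigma(B_i)\le\sigma_{\xi(t_i)}(\partial X\setminus E)+e^{Qd(o,u_io)}\,\sigma_{(\gamma_i\xi)(s_i+t_i)}(\partial X\setminus E),
\]
which tends to zero by Equation (\ref{eq:uniform}). We may assume that $\sum_i\sigma(B_i)<\infty$. Almost every $h\in G$ now satisfies $h,uh\in\Omega$ as well as $h\xi_+\notin B_i$ for all large $i$. For such $h$ the continuity of $F$ on $\widetilde E$ gives
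\begin{align*}
F(ka_{t_i}ha_{-t_i})&=l(h)^{-1}F\big(k\,a_{t_i}\bar n(h)a_{-t_i}\big)\to l(h)^{-1}y,\\
F(g_ia_{t_i}u_iha_{-t_i})&=l(u_ih)^{-1}F\big(g_i\,a_{t_i}\bar n(u_ih)a_{-t_i}\big)\to l(uh)^{-1}y.
\end{align*}
The two left hand sides are equal by Equation (\ref{eq:zoom}). We conclude using Lemma \ref{lem:constant}.
\end{proof}

\subsection*{Conformal structures}
Let $\mathfrak v$ be the first layer of the graded Lie algebra of $\overline N$, with its $M$-invariant Euclidean norm. The horizontal bundle of $\partial X$ is $G\times_P\mathfrak v$, where $N$ acts trivially on $\mathfrak v$. In the real case this is the whole tangent bundle.

Take $Y$ to be the space of inner products on $\mathfrak v$ up to scale. A $\Gamma$-invariant measurable conformal structure on the horizontal bundle is the same as a map $F$ satisfying Equation (\ref{eq:field}). The compact group $M$ is transitive on the unit sphere of $\mathfrak v$. So the only $L$-fixed point in $Y$ is the standard structure. After passing to the finite index subgroup $\Gamma\cap G$ we obtain the following. The real case is due to Sullivan \cite{Su}.

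\begin{cor}\label{cor:structure}
Let $\Gamma\le\Is(X)$ be a discrete subgroup. Every $\Gamma$-invariant measurable conformal structure on the horizontal bundle is standard at almost every point of $\Lambda_h(\Gamma)$.
\end{cor}

\section{Mostow rigidity}\label{sec:mostow}

Identify $\partial X\setminus\{\xi_-\}$ with the group $\overline N$ via $\bar n\mapsto\bar n\xi_+$, so that $A$ acts by dilations. Let $f$ be a homeomorphism of $\partial X$. Given $\xi\in\partial X$ choose $g,g'\in G$ with $g\xi_+=\xi$ and $g'\xi_+=f(\xi)$. We say that $f$ is \emph{Pansu differentiable} at $\xi$ if the limit
\[
\mathrm D_{g,g'}=\lim_{t\to+\infty}a_{-t}\circ (g')^{-1}\circ f\circ g\circ a_t
\]
exists locally uniformly on $\overline N$ and is a graded automorphism. This does not depend on the choice of $g$ and $g'$. Indeed $a_{-t}na_t\to e$ for $n\in N$, and so
\begin{equation}\label{eq:change}
\mathrm D_{gln,\,g'l'n'}=(l')^{-1}\circ \mathrm D_{g,g'}\circ l\qquad\forall l,l'\in L,\ n,n'\in N.
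\end{equation}

We use the following results of Mostow and Pansu \cite{Mo,Pa}; see also the survey \cite{Bo}.

\begin{theorem}\label{thm:pansu}
\leavevmode
\begin{enumerate}
\item Every quasi-isometry of $X$ extends to a quasiconformal homeomorphism of $\partial X$.
\item A quasiconformal homeomorphism of $\partial X$ is Pansu differentiable almost everywhere.
\item If its differential is almost everywhere a similarity of $\mathfrak v$ then it belongs to $\Is(X)$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:rigidity}]
We know that $\Lambda_h(\Gamma)$ is conull by Lemma \ref{lem:equivalent}. Passing to a subgroup of finite index, we may assume that $\Gamma$ and $f\Gamma f^{-1}$ both lie in $G$.

Let $Z$ be the conull Borel set on which $f$ is Pansu differentiable. For $g\in\widetilde Z$ let $F(g)$ be the class of the quadratic form $v\mapsto|\mathrm D_{g,g'}v|^2$ on $\mathfrak v$. By Equation (\ref{eq:change}) this class is independent of $g'$ and $F(gln)=l^{-1}F(g)$. If $\gamma\in\Gamma$ and $\gamma'=f\gamma f^{-1}$ then $\mathrm D_{\gamma g,\gamma'g'}=\mathrm D_{g,g'}$. Hence $F$ is a $\Gamma$-invariant measurable conformal structure. It is standard almost everywhere by Corollary \ref{cor:structure}. Part (3) of Theorem \ref{thm:pansu} completes the proof.
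\end{proof}

The same proof applies to real hyperbolic space of dimension at least three, where the statement is Sullivan's theorem.

\begin{proof}[Proof of Corollary \ref{cor:manifolds}]
The group $\Gamma$ is conservative by Proposition \ref{prop:criteria}. The given homeomorphism lifts to a bi-Lipschitz map $\tilde f$ of $X$ which conjugates $\Gamma$ into $\Is(X)$. By Theorems \ref{thm:pansu} and \ref{thm:rigidity} its boundary values are those of an isometry $g$. Therefore $\tilde f\gamma\tilde f^{-1}=g\gamma g^{-1}$ for all $\gamma\in\Gamma$. The geodesic homotopy from $\tilde f$ to $g$ is equivariant and descends to the quotients.
\end{proof}

\section{A uniformly quasiconformal reflection group}\label{sec:construction}

Fix $d\ge3$ and $\varepsilon>0$, and write $S^d=\R^d\cup\{\infty\}$. M\"obius and quasiconformal maps are allowed to reverse orientation. The main result of this section is Proposition \ref{prop:action}, which produces the group of Theorem \ref{thm:example} up to index two.

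\subsection*{Dilatation and non-linearity}
For an invertible matrix $B$ and for a local diffeomorphism $\phi$ denote
\[
\kappa(B)=\log\left(|B|\,|B^{-1}|\right)\quad\text{and}\quad\mathcal N_\phi(x)=|D\phi(x)^{-1}D^2\phi(x)|.
\]
We have $\kappa(BB')\le\kappa(B)+\kappa(B')$, and $\kappa(I+B)\le3|B|$ if $|B|\le\frac12$. The chain rule gives
\begin{equation}\label{eq:chain}
\mathcal N_{\phi\circ g}(x)\le|Dg(x)^{-1}|\,|Dg(x)|^2\,\mathcal N_\phi(gx)+\mathcal N_g(x).
\end{equation}
A M\"obius map $g$ with pole $q=g^{-1}(\infty)$ satisfies $\mathcal N_g(x)\le6/|x-q|$.

\subsection*{The wedge}
Write $\R^d=\mathbb C\times\R^{d-2}$ and fix an angle $\alpha\in(\frac{2\pi}3,\pi)$. Let $E_0\subset S^d$ be the closure of the wedge $\{(z,y):0\le\arg z\le\alpha\}$, and let $W=S^d\setminus E_0$. Put $\lambda=\alpha/(2\pi-\alpha)\in(\frac12,1)$. Define a homeomorphism $\iota_0:\overline W\to E_0$ by
\[
\iota_0(te^{\sqrt{-1}\theta},y)=(te^{-\sqrt{-1}\lambda\theta},y),\qquad\alpha-2\pi\le\theta\le0 .
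\]
It is the identity on $\partial E_0$, and $\kappa(D\iota_0)=\log(1/\lambda)$ on $W$.

By homogeneity $\mathcal N_{\iota_0}(z,y)$ is at most a constant multiple of $1/|z|$. In addition $\dist(\iota_0x,\partial E_0)\ge\frac12\dist(x,E_0)$. By Equation (\ref{eq:chain}) there is a constant $c_1\ge7$, depending only on $d$, such that
\begin{equation}\label{eq:wedge}
\mathcal N_{g\circ\iota_0}(x)\le\frac{c_1}{\dist(x,E_0)}\qquad\forall x\in W
\end{equation}
for every M\"obius map $g$ whose pole is not in the interior of $E_0$. We also set $c_0=e^{20}$.

\subsection*{Interpolating to a similarity}
The point of the next lemma is that the dilatation can increase only in the shell $\delta/c_0<|x|<\delta$, whose modulus does not depend on $\eta$.

\begin{lemma}\label{lem:interpolation}
For every sufficiently small $\eta>0$ there is some $b>c_0$ such that the following holds for all sufficiently small $\delta>0$. Let $\phi$ be an embedding of the closed unit ball into $\R^d$ which is a diffeomorphism on the interior. Assume that $\kappa(D\phi)\le a\le1$ and $\mathcal N_\phi(x)\le c_1/(1-|x|)$. Then there is another such embedding $\tilde\phi$, with the same image, satisfying:
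\begin{enumerate}
\item $\tilde\phi=\phi$ for $|x|\ge\delta$, and $\tilde\phi$ is a similarity for $|x|\le\delta/b$,
\item $\kappa(D\tilde\phi)\le a+10\eta$ everywhere, and $\kappa(D\tilde\phi)\le a$ for $|x|\le\delta/c_0$,
\item $\mathcal N_{\tilde\phi}(x)\le1/|x|$ for $0<|x|\le\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
After composing with a similarity we have $\phi(x)=e^Hx+R(x)$, where $H$ is symmetric with eigenvalues in $[0,a]$ and $R(0)=0$, $DR(0)=0$. The bound on $\mathcal N_\phi$ gives $|D^iR(x)|\le C|x|^{2-i}$ for $i=0,1,2$ and $|x|\le\frac12$. Here and below the constants depend only on $d$.

Fix a smooth function $\chi:\R\to[0,1]$ equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$. Choose $b$ and a smooth non-decreasing function $\tau:\R\to[0,1]$ with $|\tau'|,|\tau''|\le\eta$ such that
\[
\tau=1\text{ on }[-1,\infty),\qquad\tau(-20)\le1-4\eta,\qquad\tau=0\text{ on }(-\infty,-\log b].
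\]
Write $s=\log(|x|/\delta)$ and $\omega=x/|x|$, and define
\[
\tilde\phi(x)=e^{\tau(s)H}x+\chi(s)R(x).
\]
Property (1) is clear. For $0<|x|\le\delta$ we have
\[
D\tilde\phi(x)=e^{\tau(s)H}\left(I+\tau'(s)H\omega\omega^{\mathsf T}+O(\delta)\right)\quad\text{and}\quad|x|\,|D^2\tilde\phi(x)|=O(\eta+\delta).
\]
The term $O(\delta)$ in the first formula is absent when $s\le-1$. So $\kappa(D\tilde\phi)\le(\tau(s)+3\eta)a+O(\delta)$, again with no error term when $s\le-1$. This gives (2) and (3).

The map $\tilde\phi$ has positive Jacobian on the ball $|x|\le\delta$ and agrees with $\phi$ on its boundary. By degree theory it is a diffeomorphism onto the image of that ball under $\phi$.
\end{proof}

We now fix the parameters. Take $\alpha$ close to $\pi$ and choose small numbers $\eta_k>0$ for $k\ge1$. Set
\[
a_1=\log(1/\lambda),\qquad a_{k+1}=a_k+10\eta_k,\qquad a_\infty=\lim_k a_k.
\]
We arrange that $a_\infty\le1$ and $e^{2(d-1)a_\infty}\le1+\varepsilon$. Let $b_k$ and $\delta_k\le\frac1{100}$ be provided by Lemma \ref{lem:interpolation} for $\eta=\eta_k$. We also require $\sum_k\delta_k^d$ to be smaller than a dimensional constant, which is determined in Lemma \ref{lem:measure}.

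\subsection*{A packing by clusters of balls}
We will choose closed round balls $E_j\subset W$ with centers $p_j$, for $j\ge1$. These balls together with the wedge $E_0$ are called \emph{holes}. Each hole has a \emph{stage}. The wedge is the only hole of stage $0$. For each $k\ge1$ there are finitely many balls of stage $k$, all of the same radius $r_k$. Denote $\rho_k=r_k/\delta_k$.

\begin{lemma}\label{lem:packing}
The balls can be chosen to cover almost all of $W$, with $r_k$ decreasing and $\rho_k\le2^{-k}$, so that each ball $E_j$ of stage $k$ satisfies:
\begin{enumerate}
\item[(P1)] $4E_j$ meets no other hole of stage at most $k$,
\item[(P2)] no hole of stage $k$ meets the shell $\{\rho_k\le|x-p_j|\le c_0\rho_k\}$,
\item[(P3)] no hole of stage less than $k$ meets the ball $\{|x-p_j|\le b_k\rho_k\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U\subset\R^d$ be the complement of the holes of stage less than $k$. It is an open set. For small $r>0$ put $\rho=r/\delta_k$ and consider the points
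\[
p+q,\qquad p\in10c_0\rho\,\mathbb Z^d,\quad q\in10r\,\mathbb Z^d,\quad|q|\le\rho/4.
\]
The balls of radius $r$ around these points form a periodic set of density at least $2\theta$, where $\theta>0$ depends only on $d$. Retain the balls whose center lies in $B(0,k+1)$ and has distance greater than $b_k\rho$ from $\R^d\setminus U$. Properties (P1)--(P3) hold by construction.

If $r$ is small enough then the retained balls cover a proportion at least $\theta$ of $U\cap B(0,l)$ for each $l=1,\ldots,k$. We take $r_k$ to be such an $r$. The volume of the uncovered part of any fixed ball $B(0,l)$ then tends to zero with $k$.
\end{proof}

For $j\ge1$ let $\iota_j$ be the inversion in $\partial E_j$. Let $\mathcal C=S^d\setminus\bigcup_{j\ge0}\mathrm{int}\,E_j$. This is a compact set of measure zero.

\subsection*{Filling the holes}
Let $\Delta$ be the free product of groups of order two with generators $s_j$ for $j\ge0$. We regard its elements as reduced words. To each $w\in\Delta$ we attach an embedding $\phi_w$ into $S^d$. Its domain is $S^d$ if $w=e$, and $S^d\setminus\mathrm{int}\,E_j$ if $w$ ends with $s_j$.

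Put $\phi_e=\mathrm{id}$. If $w$ does not end with $s_j$ define
\begin{equation}\label{eq:recursion}
\phi_{ws_j}=\begin{cases}\phi_w\circ\iota_0&\text{if } j=0,\\ \widetilde{\phi_w|_{E_j}}\circ\iota_j&\text{if } j\ge1.\end{cases}
\end{equation}
The tilde denotes the result of Lemma \ref{lem:interpolation}, rescaled to the ball $E_j$ and applied with the parameters $a_k,\eta_k,\delta_k,b_k$ of its stage $k$. In both cases $\phi_{ws_j}$ has image $\phi_w(E_j)$ and agrees with $\phi_w$ on $\partial E_j$. It is smooth at the finite interior points of its domain. The next proposition shows that the recursion can be carried out.

\begin{prop}\label{prop:induction}
Each $\phi_w$ satisfies $\kappa(D\phi_w)\le a_\infty$. Assume that $w$ does not end with $s_i$ and that $E_i$ has stage $l$. Then:
\begin{enumerate}
\item If $l=0$ then $\phi_w$ agrees on $E_0$ with a M\"obius map having no pole in $\mathrm{int}\,E_0$.
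\item If $l\ge1$ then $\kappa(D\phi_w)\le a_l$ and $\mathcal N_{\phi_w}(x)\le c_1/\dist(x,\partial E_i)$ on $\mathrm{int}\,E_i$.
\item If $w$ ends with a letter whose hole has stage at most $l$ then $\mathcal N_{\phi_w}\le c_1/r_l$ on $2E_i$.
\end{enumerate}
\end{prop}

\begin{proof}
We argue by induction on the length of the word. The empty word is trivial. Note that the bound in (3), when it applies, implies the second bound in (2). Assume the proposition for $w$ and consider $\phi=\phi_{ws_j}$.

If $j=0$ then $\kappa(D\phi)=a_1$ everywhere by (1). By (P1) we have $\dist(2E_i,E_0)\ge2r_l$, so (3) follows from Equation (\ref{eq:wedge}).

Now let $E_j$ have stage $k\ge1$. Lemma \ref{lem:interpolation} is applicable by (2). For $x\notin E_j$ write $R=|x-p_j|$, so that $|\iota_jx-p_j|=r_k^2/R$. Parts (1) and (2) of that lemma say that
\begin{itemize}
\item $\phi$ is the composition of $\iota_j$ with a similarity where $R\ge b_k\rho_k$,
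\item $\kappa(D\phi)\le a_k$ outside the shell $\rho_k<R<c_0\rho_k$,
\item $\kappa(D\phi)\le a_{k+1}$ everywhere.
\end{itemize}

If $l<k$ then by (P3) the map $\phi$ is M\"obius on $E_i$, with pole $p_j\notin E_i$. This gives (1) and (2) for such holes. If $l=k$ then $\kappa(D\phi)\le a_l$ on $E_i$ by (P2). If $l>k$ then the same holds since $a_{k+1}\le a_l$.

It remains to check (3) for $l\ge k$. Equation (\ref{eq:chain}) and part (3) of Lemma \ref{lem:interpolation} give
\[
\mathcal N_\phi(x)\le\frac{r_k^2}{R^2}\left(\frac{c_1}{r_k-r_k^2/R}+\frac R{r_k^2}\right)+\frac6R\le\frac{c_1+7}{R-r_k}.
\]
On $2E_i$ we have $R-r_k\ge2r_l$ by (P1). Since $c_1\ge7$ the result follows.
\end{proof}

\subsection*{Addresses}
Let $j_1j_2\cdots$ be an infinite sequence of indices with $j_m\ne j_{m+1}$ for all $m$. Put $w_m=s_{j_1}\cdots s_{j_{m-1}}$. The compact sets $H_m=\phi_{w_m}(E_{j_m})$ are nested.

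Call an index $m\ge2$ \emph{ascending} if the stage of $E_{j_m}$ is at least that of $E_{j_{m-1}}$. There are infinitely many ascending indices, since stages cannot decrease forever.

\begin{lemma}\label{lem:shrink}
There is a constant $C=C(d)$ such that for each ascending index $m$ the Jacobian of $\phi_{w_m}$ varies by a factor of at most $C$ on $2E_{j_m}$, and $(\mathrm{diam}\,H_m)^d\le C\,\vol(H_m)$. Moreover $\bigcap_mH_m$ is a single point.
\end{lemma}

\begin{proof}
Write $\phi=\phi_{w_m}$. Integrating part (3) of Proposition \ref{prop:induction} along segments gives $|D\phi(x)^{-1}D\phi(y)|\le e^{4c_1}$ for $x,y\in2E_{j_m}$. Together with $\kappa(D\phi)\le1$ this proves the first assertion. As $\phi(2E_{j_m})\subset H_{m-1}$, the volume of $H_m$ is finite and drops by a definite factor at each ascending index. So the diameters tend to zero.
\end{proof}

We say that this point has \emph{address} $j_1j_2\cdots$. Denote $\Sigma=\bigcup_w\phi_w(\mathcal C)$. This set has measure zero, and every point outside it has an address. It is dense, since it contains the boundaries of all the sets $H_m$.

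\begin{prop}\label{prop:action}
The group $\Delta$ acts on $S^d$ by $(1+\varepsilon)$-quasiconformal homeomorphisms in such a way that
\begin{equation}\label{eq:action}
\gamma\cdot\phi_w(x)=\phi_{\gamma w}(x)\qquad\forall\gamma,w\in\Delta,\ x\in\mathcal C.
\end{equation}
The action is faithful and discrete.
\end{prop}

\begin{proof}
Consider the tree with vertex set $\Delta$ and edges $\{w,ws_j\}$. Let $\mathcal T$ be a finite subtree containing $e$. For $w\in\mathcal T$ denote
\[
S_{\mathcal T,w}=S^d\setminus\bigcup_{j\,:\,ws_j\in\mathcal T}\mathrm{int}\,E_j.
\]
By induction on the size of $\mathcal T$, the sets $\phi_w(S_{\mathcal T,w})$ tile the sphere. Two tiles meet only when they belong to adjacent vertices $w$ and $ws_j$. They then meet along the image of $\partial E_j$, on which $\phi_w=\phi_{ws_j}$.

Fix $\gamma\in\Delta$ and assume that $\gamma^{-1}\in\mathcal T$. Then $\gamma\mathcal T$ contains $e$, and $S_{\gamma\mathcal T,\gamma w}=S_{\mathcal T,w}$. So the maps $\phi_{\gamma w}\circ\phi_w^{-1}$ on the tiles fit together to a homeomorphism $\gamma_{\mathcal T}$ of $S^d$. It is a local diffeomorphism with $\kappa\le2a_\infty$ away from a closed set of $\sigma$-finite $(d-1)$-dimensional measure. Such a set is removable \cite[\S35]{Va}. Hence $\gamma_{\mathcal T}$ is quasiconformal with maximal dilatation at most $e^{2(d-1)a_\infty}\le1+\varepsilon$.

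Let $\mathcal T$ exhaust the tree. At each point of $\Sigma$ the value of $\gamma_{\mathcal T}$ is eventually the one given by Equation (\ref{eq:action}). By the compactness of quasiconformal maps normalized at three points \cite[\S\S20, 21, 37]{Va}, a subsequence converges to a $(1+\varepsilon)$-quasiconformal homeomorphism. Since $\Sigma$ is dense, Equation (\ref{eq:action}) determines this limit and shows that we obtain an action.

A word beginning with $s_j$ maps $\mathcal C$ into $E_j$. No hole contains $\mathcal C$, and the spherical diameters of the holes tend to zero. So every non-trivial element moves some point of $\mathcal C$ by a definite spherical distance.
\end{proof}

\section{Conservativity and the failure of conjugacy}\label{sec:properties}

We keep the notations of \S\ref{sec:construction}. The proof of Theorem \ref{thm:example} rests on a large set $\mathcal R$ on which none of the interpolations is felt.

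\subsection*{Points avoiding the interpolations}
Define a map $T$ on the union of the open balls by $T=\iota_j$ on $\mathrm{int}\,E_j$ for $j\ge1$. Its Euclidean Jacobian has absolute value at least one.

If $E_j$ has stage $k\ge1$, call the transition $j\to i$ \emph{admissible} if $i\ne j$ and $E_i\subset\{|x-p_j|<\rho_k\}$. In that case $E_i$ has stage at least $k$ by (P3). Let $\mathcal R$ be the set of points $x$ such that $T^{m-1}x\in\mathrm{int}\,E_{j_m}$ for all $m\ge1$, where $j_1\ge1$ and all transitions $j_m\to j_{m+1}$ are admissible. We call $j_1j_2\cdots$ the \emph{itinerary} of $x$. Note that $T(\mathcal R)\subset\mathcal R$.

By (P2), all the balls of stage $k$ in an itinerary lie within distance $\rho_k$ of the center of the first one. Since $\rho_k\le2^{-k}$ it follows that
\begin{equation}\label{eq:bounded}
|T^mx-x|\le4\qquad\forall x\in\mathcal R,\ m\ge0.
\end{equation}

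\begin{lemma}\label{lem:measure}
There is a constant $C=C(d)$ such that every ball $E_j$ of stage $k$ satisfies
\[
\vol(E_j\setminus\mathcal R)\le C\,\vol(E_j)\sum_{l\ge k}\delta_l^d.
\]
\end{lemma}

\begin{proof}
Choose $x\in E_j$ uniformly at random and condition on an admissible initial itinerary $j_1\cdots j_m$. The corresponding set of points is the image of $\mathrm{int}\,E_{j_m}$ under the M\"obius map $\iota_{j_1}\cdots\iota_{j_{m-1}}$. For $m\ge2$ the pole of this map lies in $E_{j_{m-1}}$, and hence outside $4E_{j_m}$ by (P1). So the conditional law of $y=T^{m-1}x$ is uniform on $E_{j_m}$ up to a bounded factor.

Let $l$ be the stage of $E_{j_m}$. Almost surely $Ty$ lies in the interior of a hole. If $y\notin2\delta_lE_{j_m}$ then $|Ty-p_{j_m}|<\rho_l/2$. By (P3) the hole containing $Ty$ is then a ball of radius at most $r_l$, so the next transition is admissible. The conditional probability of an inadmissible transition is therefore $O(\delta_l^d)$.

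If $y\notin\frac12E_{j_m}$ then $Ty\in2E_{j_m}$, and the next ball has stage greater than $l$ by (P1). This event has conditional probability bounded away from zero. So the expected number of steps spent in any given stage is bounded. Summing over the stages gives the lemma.
\end{proof}

The requirement on $\sum_k\delta_k^d$ made in \S\ref{sec:construction} is that $C\sum_k\delta_k^d\le\frac12$ for this constant $C$. Thus $\mathcal R$ occupies at least half of every ball $E_j$.

\begin{lemma}\label{lem:agree}
Let $x\in\mathcal R\cap E_j$. Then $w\cdot x=\phi_w(x)$ for every word $w$ not ending with $s_j$. Moreover $s_j\cdot x=Tx$.
\end{lemma}

\begin{proof}
Let $j_1j_2\cdots$ be the itinerary of $x$ and $k$ be the stage of $E_j$. Admissibility implies that $x\notin\delta_kE_j$. So $\phi_{ws_j}(Tx)=\phi_w(x)$ by Equation (\ref{eq:recursion}). Iterating this identity shows that the address of $\phi_w(x)$ is the word $w$ followed by $j_1j_2\cdots$. In particular $x$ has address $j_1j_2\cdots$.

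Fix any point $z\in\mathcal C$. Lemma \ref{lem:shrink} gives
\[
\phi_{s_{j_1}\cdots s_{j_m}}(z)\to x\quad\text{and}\quad\phi_{ws_{j_1}\cdots s_{j_m}}(z)\to\phi_w(x).
\]
The first assertion follows from Equation (\ref{eq:action}) by continuity. Applying it to the point $Tx$ gives $s_j\cdot Tx=\phi_{s_j}(Tx)=x$.
\end{proof}

\subsection*{Conservativity}
Let $\Delta^+$ be the index two subgroup of words of even length. It is free by the Kurosh subgroup theorem.

\begin{prop}\label{prop:conservative}
The group $\Delta^+$ is conservative.
\end{prop}

\begin{proof}
We first show that $\Delta\cdot\mathcal R$ is conull. Let $x\notin\Sigma$ and consider the sets $H_m$ given by its address. Lemma \ref{lem:agree} implies that $\phi_{w_m}(\mathcal R\cap E_{j_m})\subset\Delta\cdot\mathcal R$. By Lemmas \ref{lem:shrink} and \ref{lem:measure}, for ascending $m$ this subset of $H_m$ has volume at least a constant times $(\mathrm{diam}\,H_m)^d$. So $x$ is not a density point of the complement of $\Delta\cdot\mathcal R$. As $\Sigma$ is null, so is this complement.

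Suppose that $\Delta^+$ has a wandering set $V$. Quasiconformal maps preserve null sets and $\Delta^+$ is normal in $\Delta$. After translating and shrinking $V$ we may therefore assume that it is a bounded subset of $\mathcal R$.

For each even $m$, divide $V$ according to the first $m$ terms of the itinerary. By Lemma \ref{lem:agree}, on the various pieces $T^m$ coincides with distinct elements of $\Delta^+$ of length $m$. Hence $T^m$ is injective on $V$, and the sets $T^m(V)$ for even $m$ are pairwise disjoint. Each of them has volume at least $\vol(V)$. They all lie in one bounded set by Equation (\ref{eq:bounded}), which is impossible.
\end{proof}

\subsection*{The obstruction}
For a quasiconformal map $f$ let $\mu_f$ denote the pullback of the standard conformal structure. We need two classical facts about quasiconformal embeddings of a domain in $\R^d$.
\begin{itemize}
\item If maps $f_i$ of uniformly bounded dilatation converge locally uniformly to an embedding $g$, and $\mu_{f_i}$ converges locally in measure to the standard structure, then $g$ is $1$-quasiconformal. This is a case of the good approximation theorem of \cite{Tu86}.
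\item If $d\ge3$ then a $1$-quasiconformal embedding is the restriction of a M\"obius map. This is Liouville's theorem in the form due to Gehring and Reshetnyak, see \cite{Ma13}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:example}]
By Propositions \ref{prop:action} and \ref{prop:conservative} the group $\Delta^+$ is a discrete conservative free group of $(1+\varepsilon)$-quasiconformal maps. Suppose that $f\Delta^+f^{-1}$ is a M\"obius group for some quasiconformal homeomorphism $f$. We may assume that $f$ fixes $0$ and $\infty$.

The group $f\Delta^+f^{-1}$ is discrete and conservative, and it is normalized by the quasiconformal maps $fs_jf^{-1}$. By Sullivan's theorem (see \S\ref{sec:mostow}) these maps are M\"obius as well. In particular $\mu_f$ is $\Delta$-invariant.

We claim that $\mu_f$ is standard almost everywhere on $\mathcal R$. The maps $s_j$ and $\iota_j$ agree on $\mathcal R\cap E_j$ by Lemma \ref{lem:agree}, so their derivatives agree almost everywhere on that set. Therefore $T^*\mu_f=\mu_f$ almost everywhere on $\mathcal R$. Define a conformal structure $\mu'$ as follows. At a point $x$ with $T^mx\in\mathcal R$ for some $m\ge0$ let $\mu'=(T^m)^*\mu_f$, which does not depend on $m$. At all other points let $\mu'$ be standard.

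For $j\ge1$ and $x\notin\partial E_j$, one of the points $x$ and $\iota_jx$ is the image of the other under $T$. So $\mu'$ is invariant under the discrete M\"obius group $\Gamma$ generated by the inversions $\iota_j$ with $j\ge1$. At a point of $\mathcal R$ the iterates of $T$ are given by distinct elements of $\Gamma$. Their spherical Jacobians at that point are bounded away from zero, by Equation (\ref{eq:bounded}). Hence $\mathcal R\subset\Lambda_h(\Gamma)$, and the claim follows from Corollary \ref{cor:structure}.

We now zoom in at the point $0$, which lies on the edge of the wedge. By (P1) any ball $E_j$ meeting $B(0,t)$ is contained in $B(0,2t)$. The least stage of such a ball tends to infinity as $t\to0$. Lemma \ref{lem:measure} gives
\[
\lim_{t\to0}t^{-d}\,\vol\big(B(0,t)\cap(W\setminus\mathcal R)\big)=0.
\]
Fix a unit vector $v$. Along some sequence $t_i\to0$ the maps $f_i(x)=f(t_ix)/|f(t_iv)|$ converge to a quasiconformal homeomorphism $g$ of $S^d$. The structures $\mu_{f_i}$ converge locally in measure on $W$ to the standard one. By the two facts above $g$ agrees on $\overline W$ with a M\"obius map.

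On the other hand, the non-trivial M\"obius map $fs_0f^{-1}$ fixes the topological $(d-1)$-sphere $f(\partial E_0)$ pointwise. So $f(\partial E_0)$ is a round sphere through $0$ and $\infty$, that is, a hyperplane. As $\partial E_0$ is invariant under scaling, $g(\partial E_0)$ is the same hyperplane. We have found a M\"obius map taking the boundary of a wedge of angle $\alpha\ne\pi$ onto a hyperplane. This contradiction completes the proof.
\end{proof}

\begin{thebibliography}{McM96}

\bibitem[AK70]{AK} D.~V. Anosov and A.~B. Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trudy Moskov. Mat. Obshch. 23 (1970).

\bibitem[Apa23]{Ap} B. Apanasov, \emph{Dynamics in nilpotent groups and deformations of locally symmetric rank one manifolds}, abstract, Algebraic and Geometric Methods of Analysis, 2023.

\bibitem[BKM09]{BKM} M. Bonk, B. Kleiner and S. Merenkov, \emph{Rigidity of Schottky sets}, Amer. J. Math. 131 (2009).

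\bibitem[Bou18]{Bo} M. Bourdon, \emph{Mostow type rigidity theorems}, Handbook of Group Actions IV, Adv. Lect. Math. 41, 2018, 139--188.

\bibitem[FS87]{FS} M. Freedman and R. Skora, \emph{Strange actions of groups on spheres}, J. Differential Geom. 25 (1987).

\bibitem[Fur63]{Fu} H. Furstenberg, \emph{A Poisson formula for semi-simple Lie groups}, Ann. of Math. 77 (1963).

\bibitem[GP76]{GP} F.~W. Gehring and B.~P. Palka, \emph{Quasiconformally homogeneous domains}, J. Analyse Math. 30 (1976).

\bibitem[GL23]{GL} I. Gekhtman and A. Levit, \emph{Stationary random subgroups in negative curvature}, arXiv preprint, 2023.

\bibitem[HK68]{HK} S. Helgason and A. Kor\'anyi, \emph{A Fatou-type theorem for harmonic functions on symmetric spaces}, Bull. Amer. Math. Soc. 74 (1968).

\bibitem[HP97]{HP} S. Hersonsky and F. Paulin, \emph{On the rigidity of discrete isometry groups of negatively curved spaces}, Comment. Math. Helv. 72 (1997), 349--388.

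\bibitem[Kai10]{Ka} V.~A. Kaimanovich, \emph{Hopf decomposition and horospheric limit sets}, Ann. Acad. Sci. Fenn. Math. 35 (2010).

\bibitem[Mah64]{Mah} D. Maharam, \emph{Incompressible transformations}, Fund. Math. 56 (1964).

\bibitem[Mar86]{Ma86} G.~J. Martin, \emph{Discrete quasiconformal groups that are not the quasiconformal conjugates of M\"obius groups}, Ann. Acad. Sci. Fenn. Ser. A I Math. 11 (1986).

\bibitem[Mar13]{Ma13} G.~J. Martin, \emph{The theory of quasiconformal mappings in higher dimensions, I}, arXiv:1311.0899.

\bibitem[McK87]{McK} M.~J.~M. McKemie, \emph{Quasiconformal groups with small dilatation}, Ann. Acad. Sci. Fenn. Ser. A I Math. 12 (1987).

\bibitem[McM96]{McM} C.~T. McMullen, \emph{Renormalization and 3-manifolds which fiber over the circle}, Ann. of Math. Studies 142, Princeton, 1996.

\bibitem[Mos73]{Mo} G.~D. Mostow, \emph{Strong rigidity of locally symmetric spaces}, Ann. of Math. Studies 78, Princeton, 1973.

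\bibitem[Pan89]{Pa} P. Pansu, \emph{M\'etriques de Carnot--Carath\'eodory et quasiisom\'etries des espaces sym\'etriques de rang un}, Ann. of Math. 129 (1989).

\bibitem[Sul81]{Su} D. Sullivan, \emph{On the ergodic theory at infinity of an arbitrary discrete group of hyperbolic motions}, Riemann Surfaces and Related Topics, Ann. of Math. Studies 97, Princeton, 1981, 465--496.

\bibitem[Tuk80]{Tu80} P. Tukia, \emph{On two-dimensional quasiconformal groups}, Ann. Acad. Sci. Fenn. Ser. A I Math. 5 (1980).

\bibitem[Tuk81]{Tu81} P. Tukia, \emph{A quasiconformal group not isomorphic to a M\"obius group}, Ann. Acad. Sci. Fenn. Ser. A I Math. 6 (1981).

\bibitem[Tuk86]{Tu86} P. Tukia, \emph{On quasiconformal groups}, J. Analyse Math. 46 (1986).

\bibitem[V\"ai71]{Va} J. V\"ais\"al\"a, \emph{Lectures on $n$-dimensional quasiconformal mappings}, Lecture Notes in Math. 229, Springer, 1971.

\bibitem[Yue96]{Yu} C. Yue, \emph{Mostow rigidity of rank 1 discrete groups with ergodic Bowen--Margulis measure}, Invent. Math. 125 (1996).

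\end{thebibliography}

\end{document}
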